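\documentclass[11pt]{article}
\usepackage[a4paper, total={7in, 9in}]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[authoryear,round]{natbib}

\newtheorem{assumption}{Assumption}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\title{\sc Brenier Maps at Most Halve Codimension\\ the dimension of sign curves and nonlinear principal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multivariate quantiles and nonlinear components based on measure transportation carry the lines and subspaces of a reference space into the sample space. The resulting sets are smooth under H\"older-continuous densities, but their dimension has remained undetermined under the standard assumption that densities are locally bounded away from zero and infinity. We solve this problem for all $1\le k<d$. The image of a $k$-dimensional flat of $\R^d$ has Hausdorff dimension at most $\lfloor (d+k)/2\rfloor$, and this bound cannot be lowered. Thus, the dimension of a hyperplane is always preserved, while that of a center-outward sign curve can be arbitrarily close to $\lceil d/2\rceil$. Continuity of the densities restores the dimension~$k$, but we show that it does not guarantee locally finite length or area.
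\end{abstract}

\section{Introduction}

Monotone measure transportation, the modern theory of which begins with \cite{Brenier91} and \cite{McCann95}, has become a standard way of equipping a multivariate distribution with curvilinear coordinates. A simple reference distribution is pushed forward to the distribution ${\rm P}$ of interest by the gradient $\nabla u$ of a convex function, known as a {\it Brenier map}. The radii and subspaces of the reference space are thereby turned into objects adapted to ${\rm P}$. These objects are called curves and manifolds, and topologically they are. Whether they also have the metric size that these names suggest is the subject of this paper.

\subsection{Curves and manifolds defined by transportation}

Two constructions are of particular interest. The {\it center-outward quantile function} $\Q_\pm$ of \cite{CGHH17} and \cite{HBCM21} is the Brenier map pushing the spherical uniform over the unit ball forward to ${\rm P}$. It maps the radii of the ball to the {\it sign curves} of ${\rm P}$. In the nonlinear component analysis of \cite{GS23}, the reference is the standard normal, and a $k$-dimensional summary of ${\rm P}$ takes its values in the image of a $k$-dimensional linear subspace. We call that image a {\it principal manifold}.

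In both cases, the map is a homeomorphism (away from the origin, for $\Q_\pm$) as soon as the density of ${\rm P}$ is locally bounded away from zero and infinity \citep{Fig18, CEF19}. Homeomorphisms, however, can raise Hausdorff dimension. This leads to the following question.
\begin{quote}
{\it How large can the image of a $k$-dimensional flat be under a Brenier map between densities that are bounded away from zero and infinity?}
\end{quote}
We are not aware of a formal conjecture on this point, nor of an answer for any $1\le k<d$.

\subsection{What regularity theory provides}

For H\"older-continuous densities, $\nabla u$ is a $C^1$ diffeomorphism. For continuous ones, it is locally H\"older with every exponent less than one, hence does not raise dimension \citep{Caf90}. For bounded densities, it is only H\"older with some exponent $\gamma>0$ \citep{Caf91, Caf92}. The resulting bound $k/\gamma$ is soon vacuous, since the examples of \cite{Wang95} show that $\gamma$ can be arbitrarily small. The Sobolev estimates of \cite{DPF13} give information on almost every line, but not on a prescribed one.

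The quasiconformal literature suggests two opposite answers. General quasiconformal maps can send a segment to a set of dimension arbitrarily close to $d$ \citep{GV73}. On the other hand, \cite{KO09}, in the work closest to ours, prove that homeomorphic solutions of the planar reduced Beltrami equation have finite $p$-variation on segments for all $p>1$, though possibly not for $p=1$. Neither result applies here. A bound on $\det D^2u$ puts no restriction on the ratios of the eigenvalues of $D^2u$, so that Brenier maps need not be quasiconformal.

\subsection{A codimension-halving principle}

We show that the answer lies between these two extremes. The image of a flat of codimension $d-k$ has codimension at least $\lceil (d-k)/2\rceil$, and nothing better is true. The rounding matters: because of it, hyperplanes always keep their dimension, while flats of codimension two or more need not.

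The factor one-half has the same origin as in the theorem of \cite{Caf93} on the dimension of the sets where a solution of $\det D^2u\ge 1$ can be affine: stretching in one direction must be compensated by compression in another. The rounding requires a further argument, which uses the fact that the same flat is present at all scales.

Section~\ref{Sec2} states the main results, and Section~\ref{Sec3} applies them to sign curves and principal manifolds. Section~\ref{Sec4} lists what remains open. All proofs are given in Appendix~\ref{App}.

\section{Images of flats: from bounded to continuous densities}\label{Sec2}

\subsection{The setting}

Throughout, $|E|$ is the Lebesgue measure of $E$, $\mathcal H^k$ is the $k$-dimensional Hausdorff measure, $\dimH$ is Hausdorff dimension, and $B$ is the open unit ball of $\R^d$. A {\it $k$-flat} is a $k$-dimensional affine subspace. We fix $1\le k<d$ and put
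\begin{equation}\label{msr}
m\coloneqq\Big\lfloor\frac{d-k}{2}\Big\rfloor,\qquad s\coloneqq k+m=\Big\lfloor\frac{d+k}{2}\Big\rfloor,\qquad r\coloneqq d-s\in\{m,m+1\}.
\end{equation}

\begin{assumption}\label{Ass}{\rm
The set $\Omega\subset\R^d$ is open and convex, $u\in C^1(\Omega)$ is strictly convex, and there are constants $0<\lambda\le\Lambda<\infty$ such that $\lambda|E|\le|\nabla u(E)|\le\Lambda|E|$ for all Borel sets $E\subset\Omega$.}
\end{assumption}

In other words, $u$ is a strictly convex Alexandrov solution of $\lambda\le\det D^2u\le\Lambda$. Brenier potentials between densities bounded away from zero and infinity on bounded convex domains satisfy this assumption \citep{Caf92}.

\subsection{The upper bound}

\begin{Thm}\label{ThmUpper}
Let Assumption~\ref{Ass} hold. There is a constant $\theta>1$, depending only on $d$ and $\Lambda/\lambda$, such that, for every $k$-flat $H$ meeting $\Omega$,
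\begin{equation}\label{upper}
k\;\le\;\dimH\nabla u(H\cap\Omega)\;\le\;k+\Big(1-\frac1\theta\Big)\Big\lfloor\frac{d-k}{2}\Big\rfloor\;\le\;\Big\lfloor\frac{d+k}{2}\Big\rfloor .
\end{equation}
In particular, the image of a hyperplane has dimension exactly $d-1$.
\end{Thm}

The proof covers $H$ by sections of $u$, which are comparable to ellipsoids, and estimates the products of the $s$ largest semi-axes of their images. This is the familiar approach to upper bounds for self-affine sets \citep{Falc88}. The number of sections is controlled through the parametrization of monotone graphs due to \cite{Minty62}, applied to the restriction of $u$ to $H$.

That count is blind to shears along $H$, which also lengthen the images. However, the matrices relating two successive scales can all be chosen to preserve $H$, so they are block triangular. In each term of a long product, an off-diagonal block can then occur only a bounded number of times. The shears therefore cost a power of the number of scales, which has no effect on dimension.

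\subsection{Sharpness}

The second theorem shows that the last member of \eqref{upper} is the exact supremum.

\begin{Thm}\label{ThmSharp}
For every $\varepsilon>0$ and every $k$-dimensional linear subspace $H$, there is a function $u$ satisfying Assumption~\ref{Ass} on $\R^d$ for some $\lambda$ and $\Lambda$, with $u(x)=\|x\|^2/2$ outside $B$, such that
$$
\dimH\nabla u(H\cap B)\ge\Big\lfloor\frac{d+k}{2}\Big\rfloor-\varepsilon .
$$
\end{Thm}

As in \cite{Wang95}, the example is built from an anisotropic rescaling that preserves the Hessian determinant. The image of $H$ then contains a self-affine set of the type studied by \cite{McM84}.

Although shears do not affect dimension, they do affect measure. The third theorem shows that the equality $\dimH\nabla u(H\cap\Omega)=k$ cannot be strengthened to local finiteness of $\mathcal H^k$, even for hyperplanes and continuous densities.

\begin{Thm}\label{ThmLength}
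For every $\varepsilon\in(0,1)$ and every $k$-dimensional linear subspace $H$, there is a function $u$ satisfying Assumption~\ref{Ass} on $\R^d$ with $\lambda=1-\varepsilon$ and $\Lambda=1+\varepsilon$ such that
\begin{enumerate}
\item[(i)] $u(x)=\|x\|^2/2$ outside $B$, $u$ is smooth away from the origin, and $\det D^2u$ extends continuously to $\R^d$;
\item[(ii)] $\mathcal H^k\big(\nabla u(H\cap B)\big)=\infty$.
\end{enumerate}
\end{Thm}

\section{Sign curves and nonlinear principal manifolds}\label{Sec3}

Let $\mathcal P^d$ be the class of distributions on $\R^d$ with a density that is bounded away from zero and infinity on every compact set. Let ${\rm U}_d$ be the spherical uniform distribution over $B$, under which the norm is uniform over $[0,1]$ and independent of the uniformly distributed direction. For ${\rm P}\in\mathcal P^d$, let $\Q$ denote either of the following maps, with domain $D$:
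\begin{enumerate}
\item[(a)] the center-outward quantile function $\Q_\pm$, pushing ${\rm U}_d$ forward to ${\rm P}$, with $D=B\setminus\{0\}$;
\item[(b)] the Brenier map pushing $\mathcal N(0,I_d)$ forward to ${\rm P}$, with $D=\R^d$.
\end{enumerate}

\begin{prop}\label{PropStat}
In both cases, the following holds for every $k$-dimensional linear subspace $H$.
\begin{enumerate}
\item[(i)] For all ${\rm P}\in\mathcal P^d$, $k\le\dimH\Q(H\cap D)\le\lfloor(d+k)/2\rfloor$.
\item[(ii)] The supremum of $\dimH\Q(H\cap D)$ over ${\rm P}\in\mathcal P^d$ is $\lfloor(d+k)/2\rfloor$.
\item[(iii)] There are a distribution ${\rm P}\in\mathcal P^d$ with continuous density and a compact set $K\subset H\cap D$ such that $\mathcal H^k(\Q(K))=\infty$.
\end{enumerate}
In case (a) with $k=1$, the same statements hold with $H\cap D$ replaced by a single open radius.
\end{prop}

Bivariate sign curves, therefore, always have dimension one, although a compact arc of such a curve may have infinite length. For $d=3$ and $d=4$, their dimension can approach two; for $d=5$ and $d=6$, three; and so on. Dimension reduction is affected in the same way: a principal manifold with $k$ parameters is only guaranteed to remove $\lceil(d-k)/2\rceil$ of the $d$ dimensions in the sense of Hausdorff.

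\section{Conclusion and outlook}\label{Sec4}

The size of the image of a $k$-flat is now known under each of the three usual assumptions on the densities. H\"older continuity yields a $C^1$ manifold. Continuity yields dimension $k$, with possibly infinite $k$-dimensional measure. Boundedness allows dimensions arbitrarily close to $\lfloor(d+k)/2\rfloor$, and none larger.

Two questions are not settled here. We do not determine the best bound for a given value of $\Lambda/\lambda$: for $d-k\ge2$, that ratio necessarily diverges in Theorem~\ref{ThmSharp} as $\varepsilon\to0$. Moreover, our upper bound uses the flatness of $H$, and does not cover the images of curved submanifolds.

\appendix
\section*{Appendix}
\section{Proofs}\label{App}

After a rigid motion, we may assume in each proof that $H=\R^k\times\{0\}$. We write $u_0(x)\coloneqq\|x\|^2/2$. Matrix norms are operator norms.

\subsection{Proof of Theorem~\ref{ThmUpper}}

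Define
$$
\Delta(x,y)\coloneqq u(x)-u(y)-\langle\nabla u(y),x-y\rangle\quad\text{and}\quad S(y,h)\coloneqq\{x\in\Omega:\Delta(x,y)<h\}.
$$
The convex set $S(y,h)$ is the {\it section} with center $y$ and height $h$. By strict convexity, its diameter tends to zero with $h$, locally uniformly in $y$. By convexity,
\begin{equation}\label{convex}
S(y,th)-y\subset t\,(S(y,h)-y),\qquad t\ge1 .
\end{equation}
In this subsection, $c$ and $C$ are positive constants depending only on $d$, $\lambda$, and $\Lambda$.

The proof rests on four lemmas. The first is classical: see \citet[Corollary~3.2.4 and Theorem~3.3.7]{Gut01} and, for the local form of the engulfing property, \citet[Section~2]{DPF13}.

\begin{Lemma}\label{LemKnown}
There is a constant $\theta=\theta(d,\Lambda/\lambda)>1$ with the following property. For every compact $K\subset\Omega$, there is $h_K>0$ such that, for $y\in K$ and $0<h\le h_K$, the section $S(y,h)$ is relatively compact in $\Omega$, and
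\begin{enumerate}
\item[(i)] $ch^{d/2}\le|S(y,h)|\le Ch^{d/2}$;
\item[(ii)] if $z\in S(y,h)$, then $S(y,h)\subset S(z,\theta h)$.
\end{enumerate}
\end{Lemma}

Put $\alpha\coloneqq1/(1+\theta)<1/2$. Fix $y_0\in H\cap\Omega$ and a closed ball $K\subset\Omega$ centered at $y_0$. In the next three lemmas, $y\in K$ and $0<h\le h_*$. The auxiliary sections used there have heights at most $Ch$ and centers close to $y$. We take $h_*$ so small that Lemma~\ref{LemKnown} applies to all of them.

\begin{Lemma}\label{LemShape}
For $0<\eta\le1$,
\begin{equation}\label{scale}
\eta^{1-\alpha}(S(y,h)-y)\subset S(y,\eta h)-y\subset\eta^{\alpha}(S(y,h)-y).
\end{equation}
Moreover, there are invertible matrices $T=T(y,h)$ such that $T(H)=H$ and
\begin{enumerate}
\item[(i)] $TB\subset S(y,h)-y\subset C\,TB$;
\item[(ii)] if $x\in S(y,\theta^2h)$, then $\|T^{-1}(x-y)\|\le C$ and $\|T^\top(\nabla u(x)-\nabla u(y))\|\le Ch$;
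\item[(iii)] if $z\in S(y,h)$, then $S(z,h)\subset S(y,\theta^2h)$, and the matrix $R\coloneqq T(y,h)^{-1}T(z,\eta h)$ has singular values in $[c\eta^{1-\alpha},C\eta^\alpha]$ and satisfies $c\eta^{d/2}\le|\det R|\le C\eta^{d/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For nearby points $x$ and $y$, Lemma~\ref{LemKnown}(ii) gives $\Delta(y,x)\le\theta\Delta(x,y)$, and the same inequality with $x$ and $y$ exchanged. Let $e$ be a unit vector and $\phi(t)\coloneqq\Delta(y+te,y)$. Since $\Delta(y,y+te)=t\phi'(t)-\phi(t)$,
$$
\frac1{1-\alpha}=1+\frac1\theta\le\frac{t\phi'(t)}{\phi(t)}\le1+\theta=\frac1\alpha .
$$
Integrating, $\rho^{1/\alpha}\le\phi(\rho t)/\phi(t)\le\rho^{1/(1-\alpha)}$ for $0<\rho\le1$. Taking $t$ with $\phi(t)=h$ yields \eqref{scale}.

(i) Let $x\in S(y,h)$, so that $y\in S(x,\theta h)$, and put $h'\coloneqq2^{1/\alpha}\theta h$. By \eqref{scale} with center $x$, the point $2y-x$ belongs to $S(x,h')$. That section contains $y$, hence is contained in $S(y,\theta h')$. With \eqref{convex}, we obtain $y-S(y,h)\subset C(S(y,h)-y)$. John's lemma, applied to the symmetric body $(S(y,h)-y)\cap(y-S(y,h))$, provides a matrix $T$ satisfying (i). Multiplying $T$ on the right by an orthogonal matrix that maps $H$ onto $T^{-1}H$, we achieve $T(H)=H$.

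(ii) The first bound follows from (i) and \eqref{convex}. For $e\in B$, it follows from (i) and \eqref{scale} that $x+Te\in S(y,Ch)$. By convexity,
$$
\langle\nabla u(x)-\nabla u(y),Te\rangle\le\Delta(x+Te,y)-\Delta(x,y)\le Ch .
$$

(iii) Two applications of Lemma~\ref{LemKnown}(ii) give $S(y,h)\subset S(z,\theta h)\subset S(y,\theta^2h)$. Passing to the difference sets $S-S$ and using (i) and \eqref{convex}, we see that each of the ellipsoids $T(y,h)B$ and $T(z,h)B$ is contained in $C$ times the other. The bounds on singular values follow from \eqref{scale} with center $z$. Those on the determinant follow from Lemma~\ref{LemKnown}(i).
\end{proof}

Now let $y\in H$ and $0<\eta\le1/2$. Choose a maximal set $\mathcal Z(y,h)$ of points $z\in H\cap S(y,h)$ for which the sections $S(z,\eta h/\theta^2)$ are pairwise disjoint. It is finite by Lemma~\ref{LemKnown}(i), and
\begin{equation}\label{cover}
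H\cap S(y,h)\subset\bigcup_{z\in\mathcal Z(y,h)}S(z,\eta h).
\end{equation}
Indeed, let $t=\eta h/\theta^2$ and $z'\in H\cap S(y,h)$. By maximality, there are $z\in\mathcal Z(y,h)$ and $x\in S(z,t)\cap S(z',t)$. Then $z,z'\in S(x,\theta t)$, and hence $S(x,\theta t)\subset S(z,\theta^2t)$.

For $z\in\mathcal Z(y,h)$, write, in the decomposition $\R^d=H\oplus H^\perp$,
$$
R_z\coloneqq T(y,h)^{-1}T(z,\eta h)=\begin{pmatrix}L_z&*\\0&W_z\end{pmatrix},\qquad
\pi_z\coloneqq\prod_{i=1}^k\max\Big\{\sigma_i(L_z),\frac{\eta}{\sigma_i(L_z)}\Big\},
$$
where the $\sigma_i$ are singular values.

\begin{Lemma}\label{LemPack}
$\sum_{z\in\mathcal Z(y,h)}\pi_z\le C$. In particular, $\mathcal Z(y,h)$ has at most $C\eta^{-k/2}$ elements.
\end{Lemma}

\begin{proof}
Let $T=T(y,h)$. For $x\in H$, put $v(x)\coloneqq\Delta(y+Tx,y)/h$ and $\Phi(x)\coloneqq x+\nabla v(x)$, the gradient being taken in $H$. Since $v$ is convex, $\Phi$ is injective. The sets
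$$
U_z\coloneqq H\cap T^{-1}\big(S(z,\eta h/\theta^2)-y\big)
$$
are disjoint. By Lemma~\ref{LemShape}(ii)--(iii), their images $\Phi(U_z)$ lie in a common ball of radius $C$. It is thus enough to prove that $\Phi(U_z)$ has $k$-dimensional volume at least $c\pi_z$.

Put $x_z\coloneqq T^{-1}(z-y)$, $\eta'\coloneqq\eta/\theta^2$, and $w(x)\coloneqq v(x_z+x)-v(x_z)-\langle\nabla v(x_z),x\rangle$. Then $U_z-x_z=\{w<\eta'\}$. By Lemma~\ref{LemShape}(i) and \eqref{convex},
$$
E\subset\{w<\eta'\}\subset CE,\qquad\text{where } E\coloneqq\theta^{-2}L_z(B\cap H).
$$
Let $E^\circ$ be the polar of $E$ in $H$, and take $a\in\delta E$ and $b\in\delta\eta'E^\circ$, with $\delta\in(0,1)$. The function
$$
x\mapsto w(x)-\langle b,x\rangle+\|x-a\|^2/2
$$
is at most $(\delta+\delta^2)\eta'$ at $x=a$, and at least $(1-C\delta)\eta'$ on $\{w=\eta'\}$. For a small $\delta=\delta(d,\lambda,\Lambda)$, it therefore has a minimum inside $\{w<\eta'\}$, at which $x+\nabla w(x)=a+b$. Hence
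$$
\Phi(U_z)\supset\Phi(x_z)+\delta(E+\eta'E^\circ).
$$
The ellipsoids $E$ and $E^\circ$ have the same axes. Their combination $E+\eta'E^\circ$ thus contains a cross-polytope with semi-axes $c\max\{\sigma_i(L_z),\eta/\sigma_i(L_z)\}$, which proves the first claim. The second follows from $\pi_z\ge\eta^{k/2}$.
\end{proof}

Recall that the norm of the exterior power $\ext{j}A$ is the product of the $j$ largest singular values of $A$. The next lemma is where the values \eqref{msr} of $m$ and $r$ enter.

\begin{Lemma}\label{LemStep}
For $0\le j\le\min\{k,r\}$,
$$
\eta^{d/2-r}\,\big\|\ext{j}L_z\big\|\,\big\|\ext{r-j}W_z\big\|\le C\eta^{\alpha m}\pi_z .
$$
\end{Lemma}

\begin{proof}
Put $\hat L\coloneqq\eta^{-1/2}L_z$, $\hat W\coloneqq\eta^{-1/2}W_z$, $\kappa\coloneqq\eta^{\alpha-1/2}\ge1$, and
$$
\hat\pi\coloneqq\eta^{-k/2}\pi_z=\prod_{i=1}^k\max\{\sigma_i(\hat L),1/\sigma_i(\hat L)\}.
$$
Both $\|\ext{j}\hat L\|$ and $1/|\det\hat L|$ are at most $\hat\pi$. Since $W_z$ and $W_z^{-1}$ are blocks of $R_z$ and $R_z^{-1}$, Lemma~\ref{LemShape}(iii) shows that the $r+m$ singular values of $\hat W$ lie in $[c/\kappa,C\kappa]$. It also shows that $|\det\hat W|\le C/|\det\hat L|\le C\hat\pi$.

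If $j\ge1$, then $r-j\le m$, so that $\|\ext{r-j}\hat W\|\le C\kappa^m$. If $j=0$, then $\|\ext{r}\hat W\|$ is $|\det\hat W|$ divided by the $m$ smallest singular values of $\hat W$, hence is at most $C\hat\pi\kappa^m$. In both cases,
$$
\big\|\ext{j}\hat L\big\|\,\big\|\ext{r-j}\hat W\big\|\le C\hat\pi\kappa^m .
$$
It remains to multiply by $\eta^{(d-r)/2}=\eta^{(k+m)/2}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{ThmUpper}]
The orthogonal projection of $\nabla u(H\cap\Omega)$ onto $H$ is the range of the gradient of $u|_{H\cap\Omega}$. That gradient is continuous and injective, so its range is open in $H$. This proves the lower bound.

For the upper bound, let $h_n\coloneqq\eta^nh_0$. Form a tree with root $y_0$, in which the children of a node $y$ of generation $n$ are the points of $\mathcal Z(y,h_n)$. By \eqref{scale}, there is $C_K$ such that, for $y\in K$ and $h\le h_*$,
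\begin{equation}\label{absolute}
C_K^{-1}h^{1-\alpha}\le\sigma_i(T(y,h))\le C_Kh^\alpha,\qquad i=1,\dots,d .
\end{equation}
A node of generation $n+1$ is thus within distance $CC_Kh_n^\alpha$ of its parent. For small $h_0$, the whole tree therefore stays in $K$. Let $\mathcal G_n$ be its $n$th generation. By \eqref{cover}, the sections $S(z,h_n)$, $z\in\mathcal G_n$, cover $H\cap S(y_0,h_0)$.

Decompose $\ext{r}\R^d$ into the orthogonal sum of the spaces $V_j\coloneqq\ext{j}H\otimes\ext{r-j}H^\perp$. Denote by $[R_z]_{ij}$ the block of $\ext{r}R_z$ that maps $V_j$ to $V_i$. Since $R_z(H)=H$, this block vanishes for $i<j$, and $[R_z]_{jj}=\ext{j}L_z\otimes\ext{r-j}W_z$. By Lemmas~\ref{LemPack} and~\ref{LemStep}, the children of any node satisfy
\begin{equation}\label{children}
\sum_z\eta^{d/2-r}\big\|[R_z]_{ij}\big\|\le
\begin{cases}
C_0\eta^{\alpha m}&\text{if }i=j,\\
C_\eta\,C_0\eta^{\alpha m}&\text{if }i>j,
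\end{cases}
\end{equation}
where $C_0=C_0(d,\lambda,\Lambda)$ does not depend on $\eta$, while $C_\eta\ge1$ does. The second line uses only $\|R_z\|\le C$ and the bound on the number of children.

Let $z\in\mathcal G_n$ have ancestral line $y_0,z_1,\dots,z_n=z$. Then $T(z,h_n)=T(y_0,h_0)R_{z_1}\cdots R_{z_n}$, and
$$
\big\|\ext{r}(R_{z_1}\cdots R_{z_n})\big\|\le\sum_{j_0\ge j_1\ge\dots\ge j_n}\ \prod_{l=1}^n\big\|[R_{z_l}]_{j_{l-1}j_l}\big\| .
$$
There are at most $(n+2)^r$ such sequences of indices, and each has at most $r$ strict decreases. For each sequence, sum over $z_n$, then over $z_{n-1}$, and so on, using \eqref{children}. With $C'$ denoting constants independent of $n$, this gives
\begin{equation}\label{total}
\sum_{z\in\mathcal G_n}h_n^{d/2-r}\big\|\ext{r}T(z,h_n)\big\|\le C'(n+2)^r\big(C_0\eta^{\alpha m}\big)^n .
\end{equation}

By Lemma~\ref{LemShape}(ii), $\nabla u(S(z,h_n))$ lies in an ellipsoid whose semi-axes $a_1\ge\dots\ge a_d$ are the numbers $Ch_n/\sigma_i(T(z,h_n))$. Since $|\det T(z,h_n)|\ge ch_n^{d/2}$ and $s=d-r$,
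$$
a_1\cdots a_s\le Ch_n^{d/2-r}\big\|\ext{r}T(z,h_n)\big\| .
$$
This ellipsoid is covered by at most $Ca_1\cdots a_s/a_s^s$ balls of radius $a_s$. By \eqref{absolute}, $h_n^{1-\alpha}/C'\le a_s\le C'h_n^\alpha$. In view of \eqref{total}, we obtain a cover of $\nabla u(H\cap S(y_0,h_0))$ for which the sum of the $t$th powers of the radii is at most
$$
C'(n+2)^r\big(C_0\eta^{e(t)}\big)^n,\qquad
e(t)\coloneqq\begin{cases}\alpha m+\alpha(t-s)&\text{if }t\ge s,\\ \alpha m-(1-\alpha)(s-t)&\text{if }t<s.\end{cases}
$$
Because $\alpha/(1-\alpha)=1/\theta$, the exponent $e(t)$ is positive for every $t>s-m/\theta$. For such a $t$, choose $\eta$ with $C_0\eta^{e(t)}<1$ and let $n\to\infty$. It follows that $\mathcal H^t(\nabla u(H\cap S(y_0,h_0)))=0$. Countably many sections $S(y_0,h_0)$ cover $H\cap\Omega$, and $s-m/\theta=k+(1-1/\theta)m$. This proves \eqref{upper}.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmSharp}}

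If $m=0$, take $u=u_0$. Assume $m\ge1$, and decompose $\R^d=\R^k\times\R^m\times\R^m\times\R^{d-k-2m}$. For $0<\ell\le\rho\le1/100$, let
$$
T\coloneqq{\rm diag}\big(\ell I,\ (\ell^2/\rho)I,\ \rho I,\ \ell I\big),\qquad
T^*\coloneqq\ell^2T^{-1}={\rm diag}\big(\ell I,\ \rho I,\ (\ell^2/\rho)I,\ \ell I\big).
$$
Then $\det T=\ell^d$ and $\|T\|=\|T^*\|=\rho$.

In the ball of radius $1/10$ of $\R^m$, choose $M\ge c_d\rho^{-m}$ points at mutual distances at least $\rho$. For $\ell$ small enough, choose in the ball of radius $1/10$ of $\R^k$ points $t_1,\dots,t_{MN}$ at mutual distances at least $10\ell/\rho$, with $MN\ge c_d(\rho/\ell)^k$. Let $\xi_1,\dots,\xi_{MN}$ list each of the former $M$ points exactly $N$ times, and put
$$
x_i\coloneqq(t_i,0,0,0)\in H,\qquad p_i\coloneqq(t_i,\xi_i,0,0),\qquad E_i\coloneqq x_i+T\overline B .
$$
The ellipsoids $E_i$ are disjoint subsets of $B$.

\begin{Lemma}\label{LemGen}
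There is a smooth function $\varphi$ on $\R^d$ with positive definite Hessian such that $\varphi=u_0$ outside $B$ and, for some constants $c_i$,
$$
\varphi(x)=c_i+\langle p_i,x\rangle+\ell^2u_0\big(T^{-1}(x-x_i)\big),\qquad x\in E_i .
$$
\end{Lemma}

\begin{proof}
Fix a smooth radial function $\beta$ with positive definite Hessian such that $\beta=u_0$ on $\overline B$ and $\|\nabla\beta\|\le2$. Then $0\le\beta(x)\le2\|x\|$. Define
$$
\varphi_i(x)\coloneqq\frac1{10}-\frac{\|t_i\|^2}2+\langle p_i,x\rangle+\ell^2\beta\big(T^{-1}(x-x_i)\big).
$$
For $\|x\|\ge1$, we have $\varphi_i(x)\le0.28\|x\|$, hence $u_0(x)-\varphi_i(x)\ge0.2$. For $x\in E_i$, we have $\|x\|\le0.11$, hence $\varphi_i(x)\ge0.07>u_0(x)$. Finally, let $x\in E_i$, $j\ne i$, and $D_{ij}\coloneqq\|t_i-t_j\|\ge10\ell/\rho$. Since $\|T^{-1}(x-x_j)\|\le D_{ij}/\ell+1$,
$$
\varphi_i(x)-\varphi_j(x)\ge\Big(\frac{D_{ij}^2}2-D_{ij}\ell\Big)-\frac{\ell^2}\rho-2\big(D_{ij}\ell+\ell^2\big)\ge\frac{D_{ij}^2}4-\frac{3\ell^2}\rho>0 .
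$$
Thus $\max\{u_0,\varphi_1,\dots,\varphi_{MN}\}$ is attained, with a uniform margin, by $u_0$ outside $B$ and by $\varphi_i$ on $E_i$.

Convolve the maximum function on $\R^{MN+1}$ with a smooth even probability density with small support. The result $\mathcal M$ is smooth and convex, with nonnegative partial derivatives summing to one. It equals the largest coordinate whenever that coordinate exceeds the others by the above margin. The function $\varphi\coloneqq\mathcal M(u_0,\varphi_1,\dots,\varphi_{MN})$ then has the required values. Its Hessian dominates a convex combination of positive definite matrices.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{ThmSharp}]
Let $\lambda$ and $\Lambda$ be the minimum and maximum of $\det D^2\varphi$, so that $0<\lambda\le1\le\Lambda<\infty$. Starting from $u_0$, define
$$
u_{n+1}(x)\coloneqq\varphi(x)+\ell^2\sum_i(u_n-u_0)\big(T^{-1}(x-x_i)\big).
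$$
By induction, $u_n$ is smooth and equals $u_0$ outside $B$. Hence $u_{n+1}=\varphi$ outside $\bigcup_iE_i$, while
$$
\nabla u_{n+1}(x_i+Ty)=p_i+T^*\nabla u_n(y),\qquad D^2u_{n+1}(x_i+Ty)=\ell^2T^{-1}D^2u_n(y)T^{-1},\qquad y\in\overline B .
$$
As $\det T=\ell^d$, all the Hessians $D^2u_n$ are positive definite, with determinants in $[\lambda,\Lambda]$. As $\ell^2<1$ and $\|T^*\|<1$, the sequence $u_n-u_0$ converges in $C^1$. The limit $u$ of $u_n$ is convex, equals $u_0$ outside $B$, and satisfies
\begin{equation}\label{self}
\nabla u(x_i+Ty)=p_i+T^*\nabla u(y),\qquad y\in\overline B .
\end{equation}

Let $\Gamma\subset H\cap B$ be the attractor of the maps $y\mapsto x_i+Ty$. It is totally disconnected, and near any point outside $\Gamma$, $u$ coincides with some $u_n$. In particular, $u$ is strictly convex. By \eqref{self}, $\nabla u(\Gamma)$ consists of the points
\begin{equation}\label{digits}
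\Big(\sum_{n\ge1}\ell^{\,n-1}t_{i_n},\ \sum_{n\ge1}\rho^{\,n-1}\xi_{i_n},\ 0,\ 0\Big),\qquad i_1,i_2,\ldots\in\{1,\dots,MN\}.
\end{equation}
Both $\Gamma$ and $\nabla u(\Gamma)$ lie in proper subspaces, hence are Lebesgue-null. The change of variables formula outside $\Gamma$ shows that Assumption~\ref{Ass} holds.

Let $\mu$ be the distribution of \eqref{digits} when the $i_n$ are independent and uniform. If two sequences $(i_n)$ first differ at position $n$, the first components in \eqref{digits} are at least $\ell^n$ apart. If two sequences $(\xi_{i_n})$ first differ at position $n$, the second components are at least $\rho^n/2$ apart. Membership in a set of diameter less than $\ell^n/2$ thus determines $i_1,\dots,i_n$, and also $\xi_{i_1},\dots,\xi_{i_{n'}}$ with $n'\coloneqq\lfloor n\log\ell/\log\rho\rfloor\ge n$. The $\mu$-measure of such a set is at most
$$
N^{-n}M^{-n'}\le M\,(\ell^n)^\tau,\qquad\text{where }\ \tau\coloneqq\frac{\log N}{\log(1/\ell)}+\frac{\log M}{\log(1/\rho)} .
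$$
By the mass distribution principle, $\dimH\nabla u(\Gamma)\ge\tau$. First choose $\rho$ so small that the second term of $\tau$ exceeds $m-\varepsilon/2$. Then choose $\ell$ so small that the first term exceeds $k-\varepsilon/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmLength}}

\begin{Lemma}\label{LemShear}
For all $\varepsilon\in(0,1)$ and $A>0$, there is a smooth function $w$ with positive definite Hessian such that $w=u_0$ outside $B$, $|\det D^2w-1|\le\varepsilon$, and $\mathcal H^k(\nabla w(H\cap B))\ge A$.
\end{Lemma}

\begin{proof}
Write $y=(y',y_d)$, and note that $H\subset\{y_d=0\}$. Fix a smooth function $\chi$ supported in $\{\|y'\|\le1/2\}$ and equal to one near a cube $[0,b]^{d-1}$. Fix also a smooth function $\zeta$ supported in $[-1,1]$ and equal to one near zero.

We construct smooth functions $w_j$, equal to $u_0$ outside $B$, with positive definite Hessian and $|\det D^2w_j-1|\le\varepsilon$, such that
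\begin{equation}\label{jet}
w_j(y)=\tfrac12\|y'\|^2+y_d\,g_j(y')+\tfrac12\big(1+\|\nabla g_j(y')\|^2\big)y_d^2+O(y_d^3).
\end{equation}
Start from $w_0=u_0$ and $g_0=0$. Given $w_j$, a number $\delta\in(0,1)$, and a frequency $\nu\ge1$, put
$$
f(y')\coloneqq\frac\delta\nu\,\chi(y')\sin(\nu y_1),\qquad
F(z)\coloneqq\zeta(\nu z_d)\Big(z_df(z')+\tfrac12z_d^2\|\nabla f(z')\|^2\Big).
$$
The derivatives of $f$ of order $l\le3$ are bounded by a constant times $\delta\nu^{l-1}$, and $|z_d|\le1/\nu$ on the support of $F$. Hence $\|\nabla F\|\le C_1\delta/\nu$ and $\|D^2F\|\le C_1\delta$, where $C_1$ depends only on $\chi$ and $\zeta$. Fix $\delta$, independently of $j$, so that every symmetric matrix within distance $2C_1\delta$ of $I$ is positive definite, with determinant within $\varepsilon/2$ of one.

Define
$$
Z(y)\coloneqq\big(y'+y_d\nabla g_j(y'),\,y_d\big),\qquad w_{j+1}\coloneqq w_j+F\circ Z,\qquad g_{j+1}\coloneqq g_j+f .
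$$
Since
$$
F(Z(y))=y_df(y')+y_d^2\Big(\langle\nabla f(y'),\nabla g_j(y')\rangle+\tfrac12\|\nabla f(y')\|^2\Big)+O(y_d^3),
$$
the expansion \eqref{jet} holds for $j+1$. For large $\nu$, the support of $F\circ Z$ lies in $B\cap\{|y_d|\le1/\nu\}$. On $\{y_d=0\}$, we have $\det DZ=1$ and, by \eqref{jet}, $D^2w_j=DZ^\top DZ$. Therefore, on the support of $F\circ Z$,
$$
D^2w_{j+1}=DZ^\top\big(I+(D^2F)\circ Z+O(1/\nu)\big)DZ,\qquad\det DZ=1+O(1/\nu),
$$
with implied constants that depend on $w_j$ but not on $\nu$. Elsewhere, the Hessian is unchanged. So $w_{j+1}$ has the required properties for every large enough $\nu=\nu_{j+1}$. We take $\nu_j\in(2\pi/b)\mathbb N$ with $\nu_{j+1}\ge3\nu_j$.

By \eqref{jet}, $\nabla w_J(y',0)=(y',g_J(y'))$, and $\partial_1g_J=\delta\sum_{j\le J}\cos(\nu_jy_1)$ on $[0,b]^{d-1}$. The area formula and the equivalence of the $L^1$ and $L^2$ norms of lacunary trigonometric sums \citep[Chapter~V, Section~8]{Zyg02} give
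$$
\mathcal H^k\big(\nabla w_J(H\cap B)\big)\ge\delta\,b^{k-1}\int_0^b\Big|\sum_{j\le J}\cos(\nu_jt)\Big|\,{\rm d}t\ge c\,\delta\,b^k\sqrt J,
$$
with an absolute constant $c>0$. Take $w=w_J$ with $J$ large.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{ThmLength}]
Choose disjoint closed balls $x_n+r_n\overline B\subset B\setminus\{0\}$ with $x_n\in H$ and $x_n\to0$. Let $w^{(n)}$ be given by Lemma~\ref{LemShear} with parameters $\varepsilon/n$ and $r_n^{-k}$, and put
$$
u(x)\coloneqq u_0(x)+\sum_{n\ge1}r_n^2\,(w^{(n)}-u_0)\big((x-x_n)/r_n\big).
$$
Away from the origin, $u$ is smooth with positive definite Hessian, and $\det D^2u(x)\to1$ as $x\to0$. Each $\nabla w^{(n)}$ is injective and is the identity outside $B$, so $\nabla u$ maps each of the balls into itself. Hence $\|\nabla u-\nabla u_0\|\le2r_n$ on the $n$th ball, which shows that $u$ is $C^1$ at the origin. It follows that $u$ is strictly convex and satisfies Assumption~\ref{Ass} and (i). Each ball contributes at least one to $\mathcal H^k(\nabla u(H\cap B))$, which proves (ii).
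\end{proof}

\subsection{Proof of Proposition~\ref{PropStat}}

(i) For ${\rm P}\in\mathcal P^d$, the map $\Q$ is continuous and injective on $D$. This is proved by \citet[Theorem~1.1]{Fig18} in case (a) and by \cite{CEF19} in case (b). Its potential is therefore $C^1$ and strictly convex on every open ball $\Omega$ with closure in $D$. For Borel sets $E\subset\Omega$, ${\rm P}(\Q(E))$ equals the reference measure of $E$. The two densities are bounded away from zero and infinity on the compact sets $\overline\Omega$ and $\Q(\overline\Omega)$, respectively, so Assumption~\ref{Ass} holds on $\Omega$. Apply Theorem~\ref{ThmUpper} to countably many such balls.

(ii) and (iii) Let $u$ be given by Theorem~\ref{ThmSharp} or Theorem~\ref{ThmLength}. Its gradient is a homeomorphism of $\R^d$, equal to the identity outside $B$. In case (b), let ${\rm P}$ be the image of $\mathcal N(0,I_d)$ by $\nabla u$.

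In case (a), choose a smooth bijection $q:(0,1)\to(0,\infty)$ with $q'>0$, such that $q(t)$ is proportional to $t^{1/d}$ near zero and $q(t)=t$ on $[1/5,4/5]$. The radial map $x\mapsto q(\|x\|)x/\|x\|$ pushes ${\rm U}_d$ forward to a distribution with a continuous positive density, which is constant near the origin. Fix $x_0\in H$ with $\|x_0\|=1/2$, and let
$$
\psi(x)\coloneqq\int_0^{\|x\|}q(t)\,{\rm d}t+\frac1{16}(u-u_0)\big(4(x-x_0)\big),\qquad x\in B .
$$
Near the closure of $x_0+B/4$, the function $\psi$ differs from $u(4(x-x_0))/16$ by an affine function. Outside that ball, it is the potential of the radial map. Hence $\psi$ is convex. Let ${\rm P}$ be the image of ${\rm U}_d$ by $\nabla\psi$.

In both cases, ${\rm P}\in\mathcal P^d$, and its density is continuous when $u$ comes from Theorem~\ref{ThmLength}. By the uniqueness theorem of \cite{McCann95}, $\Q$ equals $\nabla u$ in case (b) and $\nabla\psi$ in case (a). The image of a compact subset of $H\cap D$ thus contains a homothetic copy of $\nabla u(H\cap B)$, and the claims follow. For $k=1$, the set $H\cap(x_0+\overline B/4)$ is part of a single radius, which gives the last statement.\hfill$\square$

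\end{document}
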